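\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\Rre{\mathcal{R}^{\mathrm{re}}}
\def\Rim{\mathcal{R}^{\mathrm{im}}}
\def\ov{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
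\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Ch}{SS}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Products of Conjugacy Classes in the General Linear Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The roots of a star-shaped quiver are known to decide when given conjugacy classes in $\GL(n,\C)$ contain an irreducible tuple with product one, and when their closures contain any tuple with product one. We settle the remaining question: when does the product of the classes themselves contain the identity? The Jordan forms of the classes define a dominant weight. We show that the answer is affirmative exactly when this is a highest weight in the symmetric algebra of an explicit module built from the roots. We deduce that a tensor product of irreducible principal series characters of $\GL(n,\F_q)$ contains the trivial character if and only if the product of the corresponding complex conjugacy classes contains the identity.
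\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s1}

The subject of this paper is the equation
\begin{equation}\label{main}
A_1A_2\cdots A_k=1\qquad (A_i\in\cC_i),
\end{equation}
where $\cC_1,\dots,\cC_k$ are given conjugacy classes in $\GL(n,\C)$. We determine for which classes it has a solution.

We begin with what is known. A solution is the monodromy of a local system on the $k$-punctured sphere with prescribed local monodromies. The existence question goes back to Deligne and Simpson \cite{Sim}; see \cite{Kos} for a survey. Crawley-Boevey attached a star-shaped quiver to the classes. The corresponding multiplicative quiver variety, studied by Crawley-Boevey and Shaw \cite{CS} and by Yamakawa \cite{Yam}, parametrizes the semisimple solutions with $A_i$ in the closure $\ov{\cC}_i$. Its stable locus parametrizes the irreducible solutions of \eqref{main}. The non-emptiness of both spaces is now understood in terms of roots. The problem for closures was solved in \cite{CB1}. For irreducible solutions (the \emph{Deligne--Simpson problem}), a sufficient condition was given in \cite{CS}, and its necessity was proved by Crawley-Boevey and Hubery \cite{CH} and by Shu \cite{Shu}; see also \cite{Hen}.

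Neither result decides \eqref{main} itself. A reducible solution is an iterated extension of irreducible ones. Its Jordan forms depend on the extension classes, which the quiver variety forgets. Even for a single matrix, the possible Jordan forms of an extension are governed by the Littlewood--Richardson coefficients \cite{Kle}. To our knowledge, no criterion of root-theoretic type has been available for general classes.

To state ours, let $\xi_a$ $(a\in\Xi_i)$ be the distinct eigenvalues of $\cC_i$, and put $\Xi=\bigsqcup_i\Xi_i$. A \emph{multipartition} is a family $\mu=(\mu^a)_{a\in\Xi}$ of partitions with at most $n$ parts. It has \emph{rank} $r$ if $\sum_{a\in\Xi_i}|\mu^a|=r$ for every $i$. The classes define a multipartition $\lambda$ of rank $n$:
\[
\lambda^a_j:=\text{the number of Jordan blocks of $\cC_i$ with eigenvalue $\xi_a$ and size $\ge j$}\qquad(a\in\Xi_i).
\]
A multipartition of rank $r$ gives a dimension vector of a star-shaped quiver with $k$ arms. Its central entry is $r$, and along the $i$-th arm the entries drop successively by the numbers $\mu^a_j$, $a\in\Xi_i$. Let $\cR$ be the set of multipartitions of positive rank such that this vector is a root and
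\[
\xi^\mu:=\prod_{a\in\Xi}\xi_a^{|\mu^a|}=1.
\]
Finally let $V_\mu$ be the irreducible representation of $L:=\GL(n,\C)^{\Xi}$ with highest weight $\mu$, and put
\[
\cV:=\bigoplus_{\mu\in\cR}V_\mu .
\]

\begin{theorem}[Theorem~\ref{t:main}]\label{t:A}
The equation \eqref{main} has a solution if and only if $V_\lambda$ occurs in the symmetric algebra $\Sym\cV$.
\end{theorem}

Nothing is assumed about the eigenvalues or the Jordan forms. Only the finitely many $\mu$ of rank at most $n$ contribute. In this language, the theorem of \cite{CB1} says that there is a solution in the closures if and only if $\lambda$ is a \emph{weight} of $\Sym\cV$. Passing to the classes themselves amounts to asking that it be a \emph{highest weight}. The same statement holds for sums of adjoint orbits (Theorem~\ref{t:add}).

\begin{example}
Let $k=3$ and $n=2m$, and let $\cC_1$ be unipotent. Let $\cC_2$ and $\cC_3$ be semisimple, with distinct eigenvalues $u,u'$ and $v,v'$ respectively, each of multiplicity $m$. Assume $uu'vv'=1$, $uv\ne1$ and $uv'\neq1$. Only those $\mu$ which have at most one row at each of these four eigenvalues can contribute. They live on a diagram of type $D$, and just one of them lies in $\cR$: it has rank two and all its non-zero parts equal to $1$. So a solution exists if and only if the partition attached to $\cC_1$ occurs in $\Sym^m(\bigwedge^2\C^n)$. By Littlewood's formula this means that all Jordan blocks of $\cC_1$ have even size. For $n=4$ the block sizes $(2,2)$ and $(4)$ are allowed, while the intermediate class $(3,1)$ is not.
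\end{example}

Our second result concerns finite groups. Call a conjugacy class $\cC\subset\GL(n,\F_q)$ \emph{split} if its eigenvalues lie in $\F_q$. Green's parametrization \cite{Gre} matches the split classes with the irreducible constituents $\Theta_\cC$ of the principal series (see \S\ref{s5.1}). The identity corresponds to the trivial character, and the regular unipotent class to the Steinberg character. Fix an embedding $\F_q^\times\to\C^\times$ and apply it to the eigenvalues, keeping the sizes of the Jordan blocks. This gives a class $\widetilde\cC\subset\GL(n,\C)$.

\begin{theorem}[Theorem~\ref{t:char}]\label{t:B}
Let $\cC_1,\dots,\cC_k$ be split classes in $\GL(n,\F_q)$. Then $\Theta_{\cC_1}\otimes\cdots\otimes\Theta_{\cC_k}$ contains the trivial character if and only if $1\in\widetilde\cC_1\cdots\widetilde\cC_k$.
\end{theorem}

For generic tuples of characters, a link between such multiplicities and quiver varieties was found by Hausel, Letellier and Rodriguez-Villegas \cite{HLR} and by Letellier \cite{Let1}. Non-generic multiplicities were computed by Letellier \cite{Let2} for unipotent characters and by Scognamiglio \cite{Sco} for split semisimple ones. In particular \cite{Let2} contains a combinatorial criterion for the non-vanishing of unipotent multiplicities. What is new in Theorem~\ref{t:B} is the equivalence with the matrix equation. Its proof combines Theorem~\ref{t:A} with Letellier's positivity theorem.

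We now describe the proof of Theorem~\ref{t:A}. As in \cite{CB1}, we pass to logarithmic connections on parabolic bundles. Once the bundle is fixed, the question becomes whether a nilpotent orbit meets a certain affine subspace. We answer it with the action of $L$ on constructible functions on flag varieties. This action is due to Beilinson, Lusztig and MacPherson \cite{BLM}, and is a counterpart of the constructions of Ginzburg \cite{Gin2}, Nakajima \cite{Nak} and Yamakawa \cite[\S6]{Yam}. The connections on a given parabolic bundle define a Lagrangian subvariety which is not conic. We contract it to a characteristic cycle, as in \cite{Gin1}. The main point is that the resulting function is again supported on bundles which carry a connection, and that it still detects the Jordan form. The symmetric algebra then comes from the Krull--Schmidt theorem, as in the Hall algebras of Riedtmann \cite{Rie} and Joyce \cite{Joy}. The solution of the Deligne--Simpson problem is not used.

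The sections are arranged as follows:
\begin{itemize}
\item \S\ref{s2} collects facts on roots and on characteristic cycles.
\item \S\ref{s3} gives the criterion for a nilpotent orbit to meet an affine subspace.
\item In \S\ref{s4} we apply it to parabolic bundles and prove Theorem~\ref{t:A}.
\item \S\ref{s5} treats the characters of $\GL(n,\F_q)$.
\end{itemize}

\section{Preliminaries}\label{s2}

\subsection{Notation and convention}

We keep $n$, $k$, $\Xi$, $L$ and $V_\mu$ from the introduction, and fix a total order on each $\Xi_i$. We also use:
\begin{itemize}
\item $\xi_a$ $(a\in\Xi)$ --- elements of an abelian group, which is $\C^\times$ except in \S\ref{s4.5} and \S\ref{s5}.
\item \emph{weight} --- a family $\beta=(\beta^a_j)$ of non-negative integers indexed by $a\in\Xi$ and $1\le j\le n$. The size $|\beta^a|$, the rank and $\xi^\beta$ are defined as for multipartitions.
\item $\varepsilon^a_j$ --- the coordinate vectors.
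\item $z\cdot\beta:=\sum z^a_j\beta^a_j$ for a family $z=(z^a_j)$ of complex numbers.
\item \emph{module} --- a direct sum, possibly infinite, of copies of the $V_\mu$.
\end{itemize}

Varieties are complex algebraic. A subvariety of a symplectic variety is \emph{isotropic} if the form vanishes on its smooth locus. Subvarieties of an isotropic subvariety are isotropic \cite[\S1.3]{CG}.

\subsection{Roots of the star-shaped quiver}\label{s2.2}

Consider the star-shaped quiver whose $i$-th arm has $n|\Xi_i|-1$ vertices, with all arrows pointing towards the center. List the pairs $(a,j)$ with $a\in\Xi_i$ lexicographically. We identify a weight $\beta$ of rank $r$ with the dimension vector which is $r$ at the center and drops along the $i$-th arm by the numbers $\beta^a_j$ in this order. The symmetric form of the quiver becomes
\[
(\beta,\beta')=(2-k)rr'+\sum_{a,j}\beta^a_j\beta'^a_j .
\]
The difference of two distinct coordinate vectors belonging to the same $i$ is a real root, and its reflection is a transposition. So the property of being a root does not depend on the chosen order. We use the following facts \cite[Propositions 5.1, 5.2, 5.5]{Kac2}.
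\begin{enumerate}
\item[(K1)] A real root has $(\beta,\beta)=2$, and an imaginary root has $(\beta,\beta)\le0$.
\item[(K2)] If $\beta$ is a root, $\alpha\ne\beta$ is a real root and $(\beta,\alpha)>0$, then $\beta-\alpha$ is a root.
\item[(K3)] A non-zero rational multiple of an imaginary root is an imaginary root, provided that it lies in the root lattice.
\end{enumerate}

Write $\cR=\Rre\sqcup\Rim$ for the real and the imaginary roots. Call $\mu\in\cR$ \emph{primitive} if there is no $m\ge2$ such that $\mu/m$ is a multipartition with $\xi^{\mu/m}=1$. Real roots are primitive by (K1). By (K3), every element of $\Rim$ is a multiple of a primitive element of $\Rim$.

\begin{lemma}\label{l:merge}
Let $\mu,\mu'\in\Rim$ be proportional. If $V_\nu$ occurs in $V_\mu\otimes V_{\mu'}$, then $\nu\in\Rim$.
\end{lemma}

\begin{proof}
We have $\mu+\mu'\in\Rim$ by (K3). Each $\nu^a$ is dominated by $\mu^a+\mu'^a$. Hence $\nu$ is reached from $\mu+\mu'$ by moves $\beta\mapsto\beta-\varepsilon^a_j+\varepsilon^a_{j'}$ with $\beta^a_j>\beta^a_{j'}$. Such a move takes roots to roots by (K2). It does not increase $(\beta,\beta)$, and it does not change $\xi^\beta$.
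\end{proof}

\begin{definition}
A multipartition $\lambda$ is \emph{admissible} if $V_\lambda$ occurs in a module of the form
\begin{equation}\label{adm}
V_{\mu_1}\otimes\cdots\otimes V_{\mu_s}\otimes\bigotimes_{\nu\in\Rre}\Sym^{m_\nu}V_\nu ,
\end{equation}
where $s\ge0$, the $\mu_t\in\Rim$ need not be distinct, and almost all $m_\nu$ are zero.
\end{definition}

We will meet several modules built from $\cR$ with different multiplicities. The next proposition shows that their symmetric algebras all have the same constituents.

\begin{proposition}\label{p:adm}
Let $\cU=\bigoplus_{\mu\in\cR}V_\mu\otimes U_\mu$. Suppose that $\dim U_\mu=1$ for $\mu\in\Rre$, and that $U_\mu\neq0$ for every primitive $\mu$. Then $V_\lambda$ occurs in $\Sym\cU$ if and only if $\lambda$ is admissible.
\end{proposition}

\begin{proof}
Since $\Sym^m(V_\mu\otimes U_\mu)$ embeds in $V_\mu^{\otimes m}\otimes U_\mu^{\otimes m}$, every constituent of $\Sym\cU$ is admissible.

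Conversely, choose a module \eqref{adm} containing $V_\lambda$ with $s$ minimal. By Lemma~\ref{l:merge} no two of the $\mu_t$ are proportional, since otherwise we could replace their tensor product by one of its constituents. Write $\mu_t=m_t\nu_t$ with $\nu_t\in\Rim$ primitive. The $\nu_t$ are distinct, and $V_{\mu_t}$ occurs in $\Sym^{m_t}V_{\nu_t}$. Hence \eqref{adm} embeds in $\Sym\cU$.
\end{proof}

\subsection{Constructible functions and characteristic cycles}

Let $\CF(X)$ be the space of complex-valued constructible functions on a variety $X$. We write $\int$ for integration with respect to the Euler characteristic, and $p_*$ for integration along the fibers of a morphism $p$. If a torus $T$ acts on $X$ and $\varphi\in\CF(X)$ is invariant, then
\begin{equation}\label{loc}
\int_X\varphi=\int_{X^T}\varphi .
\end{equation}

For smooth $X$, let $\CC(\varphi)$ be the characteristic cycle of $\varphi$, and let $\Ch(\varphi)\subset T^*X$ be its support. We need the following properties; see \cite[Chapter IX]{KS}, \cite{Kas} and \cite{Ken}.
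\begin{enumerate}
\item[(C1)] $\CC$ is an isomorphism from $\CF(X)$ onto the vector space whose basis is the set of irreducible closed conic Lagrangian subvarieties of $T^*X$. It commutes with automorphisms and with restriction to open subsets. It sends the characteristic function of a smooth connected closed subvariety to its conormal bundle, up to sign.
\item[(C2)] Let $p\colon X'\to X$ be a smooth proper morphism. Then
\begin{align*}
\Ch(p^*\varphi)&=\{(x',p^*\eta)\mid (p(x'),\eta)\in\Ch(\varphi)\},\\
\Ch(p_*\varphi')&\subset\{(p(x'),\eta)\mid (x',p^*\eta)\in\Ch(\varphi')\}.
\end{align*}
\item[(C3)] (Local index formula.) Let $u_1,u_2,\dots$ be holomorphic coordinates centered at $x$, and let $\Gamma\subset T^*X$ be the graph of the form $\sum\ov{u}_s\,du_s$. Over a small ball around $x$, $\Gamma$ meets $\Ch(\varphi)$ at most in the point $(x,0)$. Their intersection number $\Gamma\cdot\CC(\varphi)$ there is $\pm\varphi(x)$.
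\end{enumerate}

\section{Nilpotent orbits and constructible functions}\label{s3}

Throughout this section we fix finite dimensional vector spaces $W_a$ $(a\in\Xi)$. We put $G:=\prod_a\GL(W_a)$ and identify its Lie algebra $\g$ with $\g^*$ by the trace. All weights and multipartitions satisfy $|\beta^a|=\dim W_a$.

\subsection{Flag varieties}\label{s3.1}

Let $X=\bigsqcup_\beta X_\beta$ be the variety of families $x=(F_a^\bullet)$ of flags
\[
W_a=F_a^0\supset F_a^1\supset\cdots\supset F_a^n=0,\qquad \dim F_a^{j-1}/F_a^j=\beta^a_j .
\]
Its cotangent bundle consists of the pairs $(x,N)\in X\times\g$ with $N_aF^{j-1}_a\subset F^j_a$. The moment map is the proper map $\pi(x,N):=N$. For a multipartition $\nu$, let $\cO_\nu\subset\g$ be the nilpotent orbit given by
\[
\rank N_a^{j-1}-\rank N_a^{j}=\nu^a_j .
\]
The image of $\pi$ is the union of these orbits. The following facts are classical; see \cite{Spa} and \cite[Chapter 4]{CG}.
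\begin{enumerate}
\item[(F1)] The map $\pi$ sends $T^*X_\nu$ onto $\ov{\cO}_\nu$ and is an isomorphism over $\cO_\nu$. In particular $\dim\cO_\nu=2\dim X_\nu$, and $\cO_\nu$ inherits a symplectic form.
\item[(F2)] For $N\in\cO_\nu$, the fiber $\pi^{-1}(N)\cap T^*X_\beta$ has pure dimension $\dim X_\beta-\frac12\dim\cO_\nu$. The number of its irreducible components is the multiplicity $K_{\nu\beta}$ of the weight $\beta$ in $V_\nu$.
\end{enumerate}

For $a\in\Xi$ and $1\le j<n$, define operators on $\CF(X)$ by
\[
(e^a_j\varphi)(x):=\int\varphi(x'),\qquad (f^a_j\varphi)(x):=\int\varphi(x'').
\]
Here $x'$ runs over the flags obtained from $x$ by enlarging $F^j_a$ by one dimension, and $x''$ over those obtained by shrinking it by one dimension. Both domains of integration are projective spaces. The $G$-invariant functions on $X\times X$ form, under convolution, the specialization at $1$ of the algebra of \cite{BLM}; this is a tensor product of Schur algebras. Therefore $\CF(X)$ is a module with Chevalley generators $e^a_j,f^a_j$, and its weight space of weight $\beta$ is $\CF(X_\beta)$.

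\begin{lemma}\label{l:iso}
A subvariety of $T^*X_\beta$ lying over $\cO_\nu$ is isotropic if and only if its image in $\cO_\nu$ is isotropic.
\end{lemma}

\begin{proof}
Consider the fiber product $T^*X_\beta\times_\g T^*X_\nu$. After a change of sign in the second factor, it is the union of the conormal bundles of the finitely many $G$-orbits in $X_\beta\times X_\nu$. So the pull-backs of the two symplectic forms agree on each of its subvarieties. Now apply (F1) and generic smoothness.
\end{proof}

Call a closed conic subset $Y\subset\pi(T^*X)$ \emph{isotropic} if every $Y\cap\cO_\nu$ is isotropic. By the lemma, $\pi(\Ch(\varphi))$ is such a set for every $\varphi$. Let $n_\nu(Y)$ be the number of irreducible components of $Y\cap\cO_\nu$ of dimension $\frac12\dim\cO_\nu$, and put
\[
\CF_Y:=\{\varphi\in\CF(X)\mid\pi(\Ch(\varphi))\subset Y\}.
\]

\begin{proposition}\label{p:MY}
For isotropic $Y$, the space $\CF_Y$ is a submodule isomorphic to $\bigoplus_\nu V_\nu^{\oplus n_\nu(Y)}$.
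\end{proposition}

\begin{proof}
The operators $e^a_j$ and $f^a_j$ are composed of a pull-back and a push-forward along $G$-equivariant maps of flag varieties. Moment maps are compatible with the pull-back of covectors along such maps. Hence $\CF_Y$ is a submodule by (C2).

The set $\pi^{-1}(Y)\cap T^*X_\beta$ is closed, conic and, by Lemma~\ref{l:iso}, isotropic. By (C1), the dimension of $\CF_Y\cap\CF(X_\beta)$ is the number of its components of dimension $\dim X_\beta$. We count them over each orbit. Centralizers in $G$ are connected, so each component of a fiber in (F2) sweeps out a bundle over $\cO_\nu$ with irreducible fibers. The count is therefore $\sum_\nu n_\nu(Y)K_{\nu\beta}$. Thus the two modules have the same character.
\end{proof}

\begin{definition}
Let $\lambda$ be a multipartition. A function $\varphi\in\CF(X_\lambda)$ is \emph{strict} if $\pi(\Ch(\varphi))$ meets $\cO_\lambda$.
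\end{definition}

\begin{corollary}\label{c:strict}
A function $\varphi\in\CF(X_\lambda)$ is strict if and only if $V_\lambda$ occurs in the submodule generated by $\varphi$.
\end{corollary}

\begin{proof}
Put $Y:=\pi(\Ch(\varphi))\subset\ov{\cO}_\lambda$ and $Y':=Y\setminus\cO_\lambda$. Both sets are closed, conic and isotropic. By Proposition~\ref{p:MY}, $V_\lambda$ does not occur in $\CF_{Y'}$, and $\CF_Y/\CF_{Y'}$ is a sum of copies of $V_\lambda$. The function $\varphi$ lies in $\CF_Y$, and it lies in $\CF_{Y'}$ exactly when it is not strict.
\end{proof}

\subsection{Limits of twisted Lagrangian subvarieties}

For a family $z=(z^a_j)$ of complex numbers, put
\[
T_zX:=\{(x,B)\in X\times\g\mid (B_a-z^a_j)F^{j-1}_a\subset F^j_a\ \text{for all}\ a,j\},\qquad\pi(x,B):=B.
\]
This is a twisted cotangent bundle \cite[\S1.4]{CG}, and $T_0X=T^*X$. It is symplectic, its fibers over $X$ are Lagrangian, and $\pi$ is the moment map. For $h$ in the Lie algebra $\g_x$ of the stabilizer of $x$, put
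\[
\langle z,h\rangle_x:=\sum_{a,j}z^a_j\Tr\bigl(h\mid F^{j-1}_a/F^j_a\bigr).
\]
The fiber of $T_zX$ over $x$ consists of the linear forms on $\g$ which extend $\langle z,\cdot\,\rangle_x$.

We will use the following charts. Choose a splitting of the flags $x$, and let $z_x\in\g$ act by $z^a_j$ on the $(a,j)$-th summand. Let $U^-$ be the unipotent radical of the opposite parabolic subgroup, and let $U:=U^-x$ be the big cell. Then
\begin{equation}\label{chart}
T^*U\longrightarrow T_zX|_U,\qquad (ux,N)\longmapsto(ux,\,N+\Ad(u)z_x)\qquad(u\in U^-)
\end{equation}
is a symplectic isomorphism. If $h\in\g$ preserves the splitting, then $\Tr(h\Ad(u)z_x)=\langle z,h\rangle_x$ for all $u\in U^-$.

Now let $H$ be a connected linear algebraic group with a homomorphism to $G$, and let $\h$ be its Lie algebra. Let $\chi\in\h^*$ be a $\C$-linear combination of differentials of characters of $H$. We put
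\[
Z(z,\chi):=\{(x,B)\in T_zX\mid\Tr(Bh)=\chi(h)\ \text{for all}\ h\in\h\},
\]
and we let $X(z,\chi)\subset X$ be its image. Both are $H$-stable. We identify a cocharacter of $H$ with its differential in $\h$.

\begin{lemma}\label{l:orbit}
For $x\in X$ the following are equivalent:
\begin{enumerate}
\item[\rm(a)] $x\in X(z,\chi)$;
\item[\rm(b)] $\chi(h)=\langle z,h\rangle_x$ for all $h\in\h_x$;
\item[\rm(c)] $\chi(\gamma)=\langle z,\gamma\rangle_x$ for all cocharacters $\gamma$ of the stabilizer $H_x$.
\end{enumerate}
If they hold, the part of $Z(z,\chi)$ over the orbit $Hx$ is irreducible and Lagrangian.
\end{lemma}

\begin{proof}
The algebra $\h_x$ is the preimage of $\g_x$. So (a) and (b) are equivalent by linear algebra, and a non-empty fiber of $Z(z,\chi)$ is an affine space whose dimension is the codimension of $Hx$. The difference of the two sides of (b) is a combination of differentials of characters of $H_x$. It vanishes if it vanishes on the Lie algebra of a maximal torus. This gives (c).

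The part over $Hx$ is thus an affine bundle whose total dimension is that of $X$ at $x$. Its tangent spaces are spanned by fiber directions and by the vector fields of $\h$. The former are isotropic. The latter are orthogonal to the whole tangent space, because the moment map for $H$ is constant.
\end{proof}

Let $\Lambda\subset Z(z,\chi)$ be an $H$-stable irreducible closed Lagrangian subvariety of $T_zX_\beta$. Let $\Lambda^\#$ be the closure of
\[
\{(\epsilon,x,\epsilon B)\mid\epsilon\in\C^\times,\ (x,B)\in\Lambda\}
\]
in $\C\times X_\beta\times\g$. Its fiber over $\epsilon=0$ is an effective cycle $\Lambda_0$ of dimension $\dim X_\beta$ in $T^*X_\beta$.

\begin{proposition}\label{p:limit}
{\rm(i)} $\Lambda_0=\CC(\varphi_\Lambda)$ for a unique $H$-invariant function $\varphi_\Lambda\in\CF(X_\beta)$.

{\rm(ii)} $\varphi_\Lambda$ vanishes outside $X(z,\chi)$.

{\rm(iii)} If $\beta$ is a multipartition and $\dim\pi(\Lambda)=\dim X_\beta$, then $\varphi_\Lambda$ is strict.
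\end{proposition}

\begin{proof}
(i) The cycle $\Lambda_0$ is conic and $H$-stable. By (C1) it is enough to show that it is isotropic. Use the chart \eqref{chart} with parameter $\epsilon z$ for the fiber over $\epsilon$. Then $\Lambda$ becomes a Lagrangian subvariety of $T^*U$, and the fiber of $\Lambda^\#$ over $\epsilon\ne0$ becomes its dilation $\epsilon\Lambda$. If $\omega$ is the symplectic form of $T^*U$, we get $\omega\wedge d\epsilon=0$ on $\Lambda^\#$. Pass to the normalization of $\Lambda^\#$. At a general point of a component of $\{\epsilon=0\}$ we have $\epsilon=t^m$ for a local analytic coordinate $t$. So $\omega\wedge dt=0$, and $\omega$ vanishes on that component.

(ii) Let $x\notin X(z,\chi)$. By Lemma~\ref{l:orbit} there is a cocharacter $\gamma$ of $H_x$ with
\[
c:=\chi(\gamma)-\langle z,\gamma\rangle_x\neq0 .
\]
Take the chart \eqref{chart} for a splitting preserved by $\gamma$. The exponential map gives coordinates $u_s$ on $U$, centered at $x$, in which $\gamma$ acts diagonally with integer weights $w_s$. Let $\eta_s$ be the dual fiber coordinates. The moment map of $\gamma$ on $T^*U$ is $\sum w_su_s\eta_s$. It equals $c$ on $\Lambda$, and hence $\epsilon c$ on $\epsilon\Lambda$. On the graph $\Gamma$ of (C3) it equals $\sum w_s|u_s|^2$, which is real.

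Choose $\epsilon_0$ with $\epsilon_0c\notin\mathbb R$. Then $t\epsilon_0\Lambda$ is disjoint from $\Gamma$ for $0<t\le1$. The part of $\Lambda^\#$ over the segment $[0,\epsilon_0]$ gives a Borel--Moore chain in $T^*U$ with boundary $\epsilon_0\Lambda-\Lambda_0$. This chain does not meet $\Gamma$ over the boundary of a small ball around $x$. So $\Lambda_0$ and $\epsilon_0\Lambda$ have the same intersection number with $\Gamma$ over the ball, namely zero. By (C3), $\varphi_\Lambda(x)=0$.

(iii) The projection $\Lambda^\#\to\C\times\g$ is proper. Its image is irreducible of dimension $\dim X_\beta+1$. The fiber of the image over $0$ is $Y:=\pi(\Ch(\varphi_\Lambda))$, which is non-empty. Hence $\dim Y=\dim X_\beta=\frac12\dim\cO_\beta$. On the other hand $Y$ is isotropic and lies in $\ov{\cO}_\beta$. Its intersection with any boundary orbit therefore has dimension less than $\frac12\dim\cO_\beta$. So $Y$ meets $\cO_\beta$.
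\end{proof}

\subsection{The criterion}

We now take $z=0$. Let $\CF(H,\chi)$ be the space of $H$-invariant constructible functions on $X$ which vanish outside $X(0,\chi)$.

\begin{lemma}\label{l:span}
The space $\CF(H,\chi)$ is a submodule of $\CF(X)$. It is spanned by the functions $\varphi_\Lambda$ with $\Lambda\subset Z(0,\chi)$.
\end{lemma}

\begin{proof}
Let $\varphi\in\CF(H,\chi)$ and $x\notin X(0,\chi)$. Take a cocharacter $\gamma$ of $H_x$ with $\chi(\gamma)\neq0$. By \eqref{loc}, the integrals defining $e^a_j\varphi$ and $f^a_j\varphi$ at $x$ reduce to the fixed points of $\gamma$. These lie outside $X(0,\chi)$, so the integrals vanish. This proves the first statement.

For the second, let $\varphi\ne0$, and let $S$ be an irreducible component of the closure of its support. Then $S$ is $H$-stable, and its general point $x$ lies in $X(0,\chi)$. Write $\chi=\sum c_t\,d\kappa_t$, where the $\kappa_t$ are characters of $H$ and the $c_t$ are linearly independent over $\Q$. By Lemma~\ref{l:orbit}(c), each $\kappa_t$ is trivial on all cocharacters of $H_x$. So $\kappa_t(H_x)$ is finite.

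Let $H$ act on $S\times\C^\times$, on the second factor through $\kappa_t$. A general orbit meets $\{x\}\times\C^\times$ in a finite set. By Rosenlicht's theorem \cite{Ros}, invariant rational functions separate general orbits, so one of them depends on the second coordinate. Expand it as a Laurent series in that coordinate. We obtain a non-zero rational function $g_t$ on $S$ which is semi-invariant, with weight a non-zero power of $\kappa_t$. Hence a suitable combination $\vartheta$ of the forms $dg_t/g_t$ is a closed $H$-invariant $1$-form whose value on the vector field of $h\in\h$ is $\chi(h)$.

Let $S^\circ\subset S$ be a smooth dense $H$-stable open subset on which $\vartheta$ is regular and $\varphi$ is constant. Let $\Lambda$ be the closure of
\[
\{(x,\eta)\in T^*X\mid x\in S^\circ,\ \eta|_{T_xS}=\vartheta_x\}.
\]
It is an $H$-stable irreducible Lagrangian subvariety contained in $Z(0,\chi)$. The cycle $\Lambda_0$ lies over $S$, and over $S^\circ$ it is the conormal bundle with multiplicity one. By (C1), $\varphi_\Lambda$ vanishes outside $S$ and is a non-zero constant on $S^\circ$. It lies in $\CF(H,\chi)$ by Proposition~\ref{p:limit}. We subtract a multiple of it from $\varphi$ and conclude by noetherian induction.
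\end{proof}

\begin{theorem}\label{t:crit}
For a multipartition $\lambda$ the following are equivalent:
\begin{enumerate}
\item[\rm(a)] there is $N\in\cO_\lambda$ with $\Tr(Nh)=\chi(h)$ for all $h\in\h$;
\item[\rm(b)] $V_\lambda$ occurs in $\CF(H,\chi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (a), and lift $N$ to a point $(x,N)\in T^*X_\lambda$. Let $\Lambda$ be the closure of the part of $Z(0,\chi)$ over $Hx$. By (F1), $\pi$ is injective near $(x,N)$, so $\dim\pi(\Lambda)=\dim X_\lambda$. By Proposition~\ref{p:limit}, $\varphi_\Lambda$ is a strict element of $\CF(H,\chi)$. Now (b) follows from Corollary~\ref{c:strict}.

Assume (b). A highest weight vector of weight $\lambda$ is strict by Corollary~\ref{c:strict}. By Lemma~\ref{l:span}, some $\varphi_\Lambda$ with $\Lambda\subset Z(0,\chi)\cap T^*X_\lambda$ is strict. So $\Lambda_0$ meets $\pi^{-1}(\cO_\lambda)$. This set is open and conic in $T^*X_\lambda$, and hence $\Lambda$ meets it too. This gives (a).
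\end{proof}

\begin{remark}
Results in the spirit of the implication (b)$\Rightarrow$(a), for annihilator varieties of distinguished $\g$-modules, were obtained by Gourevitch and Sayag \cite{GS}.
\end{remark}

\section{Parabolic bundles}\label{s4}

\subsection{Logarithmic connections}

Fix distinct points $p_1,\dots,p_k\in\P^1$, and numbers $\zeta_a$ with $\exp(-2\pi\sqrt{-1}\,\zeta_a)=\xi_a$.

\begin{definition}
A \emph{coarse bundle} $\cE$ is a vector bundle $E$ on $\P^1$ with a flag in each fiber $E|_{p_i}$, whose successive quotients $W_a(\cE)$ are indexed by $a\in\Xi_i$ and may be zero. Let $X(\cE)$ be the variety $X$ of \S\ref{s3.1} for these spaces.

A \emph{parabolic bundle} is a pair $(\cE,x)$ with $x\in X(\cE)$. Equivalently, it is a vector bundle with a flag of length $n|\Xi_i|$ at each $p_i$. Its \emph{weight} is the $\beta$ with $x\in X_\beta$, and its \emph{degree} is $\deg E$. It is \emph{balanced} if $\deg E+\sum_a\zeta_a|\beta^a|=0$.
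\end{definition}

Both kinds of bundles form Krull--Schmidt categories. The group $\Aut\cE$ is connected, being open in $\End\cE$. Its orbits in $X(\cE)$ are the isomorphism classes of parabolic bundles with underlying coarse bundle $\cE$.

An endomorphism $h$ of $E$ has constant eigenvalues. Let $E=\bigoplus_tE_t$ be the decomposition into generalized eigenbundles, and put $b(h):=\sum_t t\deg E_t$. The next lemma is a form of the criterion of Weil and Atiyah; compare \cite[\S7]{CB1}.

\begin{lemma}\label{l:weil}
{\rm(i)} The function $b$ is linear. On $\End\cE$ it is a combination of differentials of characters of $\Aut\cE$.

{\rm(ii)} Let $B_a\in\End W_a(\cE)$ be given. There is a logarithmic connection on $E$ with poles at the $p_i$, whose residues preserve the flags and induce the $B_a$, if and only if
\[
b(h)+\sum_a\Tr\bigl(B_a\,h|_{W_a(\cE)}\bigr)=0\qquad\text{for all}\ h\in\End\cE .
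\]
\end{lemma}

\begin{proof}
Write $E=\bigoplus_s\cO(d_s)$. An endomorphism of $E$ is block triangular with constant diagonal blocks, so $b(h)=\Tr(\diag(d_s)\,h(p_1))$. Thus $b$ is linear. It vanishes on nilpotent elements. Hence on $\End\cE$ it is a combination of the traces of the simple modules of this algebra, which proves (i).

The bundle $E$ has a logarithmic connection with a single pole at $p_1$ and residue $-\diag(d_s)$. Any other logarithmic connection differs from it by a logarithmic $\mathcal{E}nd\,E$-valued $1$-form. By Serre duality, the residues of such forms fill the annihilator of $\End E$ in $\bigoplus_i\End(E|_{p_i})$. So a tuple $(\widetilde B_i)$ is the tuple of residues of a connection if and only if the linear form
\[
h\longmapsto b(h)+\sum_i\Tr(\widetilde B_i\,h(p_i))
\]
vanishes on $\End E$. Take $\widetilde B_i$ preserving the flags and inducing the $B_a$. We are free to add endomorphisms which preserve the flags and induce zero. The annihilator of these in $\End E$ is $\End\cE$. This proves (ii).
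\end{proof}

We apply \S\ref{s3} to the group $H=\Aut\cE$ and the linear form
\[
\chi_\cE(h):=-b(h)-\sum_a\zeta_a\Tr\bigl(h|_{W_a(\cE)}\bigr).
\]
Put
\[
M:=\bigoplus_\cE\CF(\Aut\cE,\chi_\cE),
\]
where $\cE$ runs over representatives of the isomorphism classes of non-zero coarse bundles. We regard elements of $M$ as functions on the set of isomorphism classes of parabolic bundles.

\begin{proposition}\label{p:M}
The equation \eqref{main} has a solution if and only if $V_\lambda$ occurs in $M$.
\end{proposition}

\begin{proof}
For fixed $i$, no two of the $\zeta_a$ $(a\in\Xi_i)$ differ by an integer. By \cite{Del}, a local system with local monodromies in the $\cC_i$ extends to a logarithmic connection whose residues have these eigenvalues. Conversely, for any such connection the local monodromy at $p_i$ is conjugate to the exponential of $-2\pi\sqrt{-1}$ times the residue. The generalized eigenspaces of the residues define a coarse bundle.

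Hence \eqref{main} has a solution if and only if some coarse bundle $\cE$ with $\dim W_a(\cE)=|\lambda^a|$ has a connection as in Lemma~\ref{l:weil}(ii), with $B_a=\zeta_a+N_a$ and $N\in\cO_\lambda$. The condition of that lemma reads $\Tr(Nh)=\chi_\cE(h)$. Now apply Theorem~\ref{t:crit}.
\end{proof}

\begin{lemma}\label{l:summand}
A point $x\in X(\cE)$ lies in $X(z,-b)$ if and only if $d+z\cdot\beta=0$ for every indecomposable summand of $(\cE,x)$, where $\beta$ and $d$ are the weight and the degree of the summand. It lies in $X(0,\chi_\cE)$ if and only if every indecomposable summand is balanced.
\end{lemma}

\begin{proof}
We use Lemma~\ref{l:orbit}(b). The algebra $\h_x=\End(\cE,x)$ is spanned by its nilpotent elements and its primitive idempotents. The form $b+\langle z,\cdot\,\rangle_x$ vanishes on the former. On the projection to a summand it takes the value $d+z\cdot\beta$. The second statement is the case $z^a_j=\zeta_a$.
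\end{proof}

We need Crawley-Boevey's version of Kac's theorem.

\begin{theorem}[\cite{CB2}]\label{t:kac}
Let $\beta$ be a weight of positive rank and let $d$ be an integer. There is an indecomposable parabolic bundle of weight $\beta$ and degree $d$ if and only if $\beta$ is a root. If $\beta$ is a real root, it is unique up to isomorphism.
\end{theorem}

Let $\cI=\bigsqcup_\beta\cI_\beta$ be the set of isomorphism classes of balanced indecomposable parabolic bundles, sorted by weight. The degree of a balanced bundle is determined by its weight, and this number is an integer exactly when $\xi^\beta=1$. So for a multipartition $\mu$ we have
\begin{equation}\label{Imu}
\cI_\mu\neq\emptyset\iff\mu\in\cR,\qquad\text{and}\qquad|\cI_\mu|=1\quad\text{for}\ \mu\in\Rre .
\end{equation}

\subsection{Direct sums}

Let $M_s\subset M$ consist of the functions which vanish on all bundles with more than $s$ indecomposable summands. Then $M_0=0$ and $M=\bigcup_sM_s$.

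For coarse bundles $\cE_1,\dots,\cE_s$, consider the constructible functions on $\prod_tX(\cE_t)$ which are invariant under $\prod_t\Aut\cE_t$, and which vanish unless every $(\cE_t,x_t)$ is balanced and indecomposable. Let $\cF_s$ be the direct sum of these spaces over all $s$-tuples of representatives. Its elements are functions on $\cI^s$, and the symmetric group $\mathfrak S_s$ permutes the variables. We put
\[
\cU:=\cF_1=M_1 .
\]

\begin{proposition}\label{p:gr}
{\rm(i)} Each $M_s$ is a submodule of $M$.

{\rm(ii)} The space $\cF_s$ is an $L^s$-module containing $\cU^{\otimes s}$.

{\rm(iii)} For the diagonal action of $L$, we have $M_s/M_{s-1}\simeq\cF_s^{\mathfrak S_s}$.
\end{proposition}

\begin{proof}
For $\varphi\in M$ and non-zero coarse bundles $\cE_1,\dots,\cE_s$, define a function on $\prod_tX(\cE_t)$ by
\[
(\rho_s\varphi)(x_1,\dots,x_s):=\varphi\bigl((\cE_1,x_1)\oplus\cdots\oplus(\cE_s,x_s)\bigr).
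\]
By the Krull--Schmidt theorem it is non-zero for only finitely many tuples of representatives. Let $e$ be one of the operators $e^a_j,f^a_j$, and let $e^{(t)}$ be the same operator in the $t$-th variable. The torus $(\C^\times)^s$ scaling the summands acts on the projective space over which $e\varphi$ is integrated. Its fixed points are the flags obtained by modifying just one $x_t$. So \eqref{loc} gives
\begin{equation}\label{coprod}
\rho_s(e\varphi)=\sum_te^{(t)}\rho_s(\varphi).
\end{equation}
Since $M_{s-1}$ is the kernel of $\rho_s$, this proves (i).

The construction of \S\ref{s3.1} makes $\CF(\prod_tX(\cE_t))$ an $L^s$-module. If we fix all variables but one in an element of $\cF_s$, we get an element of $\cU$. As $\cU$ is a submodule by (i), the $e^{(t)}$ preserve $\cF_s$. This proves (ii).

By Lemma~\ref{l:summand} and \eqref{coprod}, $\rho_s$ induces an injective homomorphism $M_s/M_{s-1}\to\cF_s^{\mathfrak S_s}$. Given $\psi\in\cF_s^{\mathfrak S_s}$, put
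\[
\varphi(y_1\oplus\cdots\oplus y_s):=\psi(y_1,\dots,y_s)\qquad(y_t\in\cI),
\]
and let $\varphi$ vanish on all other bundles. This is well defined by the Krull--Schmidt theorem. A non-zero level set of $\varphi$ in $X(\cE)$ is the $\Aut\cE$-saturation of the images of finitely many constructible sets under the direct sum maps, so it is constructible. Thus $\varphi\in M_s$ and $\rho_s\varphi=\psi$.
\end{proof}

\begin{proposition}\label{p:upper}
If $V_\lambda$ occurs in $\cF_s^{\mathfrak S_s}$, then $\lambda$ is admissible.
\end{proposition}

\begin{proof}
Decompose $\cF_s$ under $L^s$:
\[
\cF_s=\bigoplus_{\vec\mu=(\mu_1,\dots,\mu_s)}V_{\mu_1}\otimes\cdots\otimes V_{\mu_s}\otimes U_{\vec\mu}.
\]
Here $U_{\vec\mu}$ is the space of highest weight vectors of weight $\vec\mu$. It consists of functions on $\cI_{\mu_1}\times\cdots\times\cI_{\mu_s}$. By \eqref{Imu} it is zero unless all $\mu_t$ lie in $\cR$.

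Let $\Sigma\subset\mathfrak S_s$ be generated by the transpositions $(t,t')$ with $\mu_t=\mu_{t'}\in\Rre$. It acts on the summand for $\vec\mu$ by permuting the factors $V_{\mu_t}$ and the variables of $U_{\vec\mu}$. The action on $U_{\vec\mu}$ is trivial, because $\cI_{\mu_t}$ is a single point for real $\mu_t$. So the $\Sigma$-invariants of this summand form a sum of copies of a module \eqref{adm}. The component of an $\mathfrak S_s$-invariant function in this summand is $\Sigma$-invariant, and the proposition follows.
\end{proof}

\subsection{Primitive roots}

It remains to show that $\cU$ is large enough. For this we apply Proposition~\ref{p:limit} with $z\neq0$.

\begin{proposition}\label{p:lower}
If $\mu\in\cR$ is primitive, then $V_\mu$ occurs in $\cU$.
\end{proposition}

\begin{proof}
By \eqref{Imu} there is a balanced indecomposable bundle $(\cE,x)$ of weight $\mu$. Let $d$ be its degree. Choose $z$ in the affine hyperplane $d+z\cdot\mu=0$, outside countably many proper affine subspaces, so that
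\[
d'+z\cdot\beta\neq0
\]
for every integral pair $(\beta,d')$ which is not proportional to $(\mu,d)$. In particular the entries of $z$ are distinct.

We claim that $X(z,-b)\cap X_\mu$ is the set of indecomposable points of $X_\mu$. It contains them by Lemma~\ref{l:summand}. Conversely, a summand of a point of $X(z,-b)\cap X_\mu$ has weight and degree $\frac uv(\mu,d)$, for some coprime positive integers $u\le v$. Then $(\mu/v,d/v)$ is integral, which forces $\xi^{\mu/v}=1$. As $\mu$ is primitive, $v=1$, and the claim follows.

Let $\Lambda$ be the closure of the part of $Z(z,-b)$ over the orbit of $x$. It is Lagrangian by Lemma~\ref{l:orbit}. The map $\pi$ is injective on $T_zX_\mu$, because the entries of $z$ are distinct and so the flags are recovered from the eigenspaces. Hence $\dim\pi(\Lambda)=\dim X_\mu$. By Proposition~\ref{p:limit}, $\varphi_\Lambda$ is strict, invariant under $\Aut\cE$, and supported on indecomposable points. These points are balanced, since this property depends only on $\cE$. So $\varphi_\Lambda\in\cU$, and Corollary~\ref{c:strict} applies.
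\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{t:main}
Let $\cC_1,\dots,\cC_k$ be conjugacy classes in $\GL(n,\C)$, with associated multipartition $\lambda$. The following are equivalent:
\begin{enumerate}
\item[\rm(a)] there are $A_i\in\cC_i$ with $A_1\cdots A_k=1$;
\item[\rm(b)] $\lambda$ is admissible;
\item[\rm(c)] $V_\lambda$ occurs in $\Sym\cV$.
\end{enumerate}
\end{theorem}

\begin{proof}
Conditions (b) and (c) are equivalent by Proposition~\ref{p:adm}. By Propositions~\ref{p:M} and \ref{p:gr}, condition (a) holds if and only if $V_\lambda$ occurs in $\cF_s^{\mathfrak S_s}$ for some $s$. So (a) implies (b) by Proposition~\ref{p:upper}.

By \eqref{Imu}, all highest weights of $\cU$ lie in $\cR$, and a real root has multiplicity at most one. By Proposition~\ref{p:lower}, every primitive element of $\cR$ occurs. So $\cU$ satisfies the hypotheses of Proposition~\ref{p:adm}. If $\lambda$ is admissible, $V_\lambda$ therefore occurs in some $\Sym^s\cU\subset\cF_s^{\mathfrak S_s}$. Thus (b) implies (a).
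\end{proof}

\subsection{The additive case}\label{s4.5}

Consider adjoint orbits in $\mathfrak{gl}(n,\C)$ with eigenvalues $\zeta_a$ $(a\in\Xi_i)$. Define $\lambda$ as before, and define $\cR$ and $\cV$ with the condition $\sum_a\zeta_a|\mu^a|=0$ in place of $\xi^\mu=1$.

\begin{theorem}\label{t:add}
There are matrices in the given orbits with sum zero if and only if $V_\lambda$ occurs in $\Sym\cV$.
\end{theorem}

\begin{proof}
We repeat the argument using only coarse bundles for which $E$ is trivial. This class is closed under direct sums and summands. A logarithmic connection on the trivial bundle is a tuple of residues with sum zero, so Proposition~\ref{p:M} holds without any appeal to monodromy. Parabolic bundles are now the representations of the star-shaped quiver in which all maps are injective. An indecomposable representation which is non-zero at the center has this property. So Kac's theorem \cite{Kac1} takes the place of Theorem~\ref{t:kac} and gives \eqref{Imu}. The rest is unchanged, with all degrees equal to zero.
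\end{proof}

\begin{corollary}
Let $\lambda^1,\dots,\lambda^k$ be partitions of $n$. Nilpotent matrices with Jordan types conjugate to the $\lambda^i$ and with sum zero exist if and only if unipotent matrices of the same types with product one exist. Both exist if the tensor product of the irreducible representations of $\mathfrak S_n$ labelled by the $\lambda^i$ contains the trivial representation.
\end{corollary}

\begin{proof}
The set $\cR$ is the same in the two problems. It contains the multipartition of rank one, so $\Sym\cV$ contains $\Sym^n(\C^n\otimes\cdots\otimes\C^n)$. The last statement follows from Schur--Weyl duality.
\end{proof}

\section{Characters of finite general linear groups}\label{s5}

\subsection{Principal series characters}\label{s5.1}

Fix an isomorphism $\xi\mapsto\hat\xi$ from $\F_q^\times$ to its group of characters. For a partition $\nu$ of $m$, let $\Theta_\nu$ be the unipotent character of $\GL(m,\F_q)$. These are determined by the rule that the permutation character on the flags of type $\beta$ is $\sum_\nu K_{\nu\beta}\Theta_\nu$.

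Let $\cC_1,\dots,\cC_k$ be split classes in $\GL(n,\F_q)$, with eigenvalues $\xi_a\in\F_q^\times$ and multipartition $\lambda$. For a multipartition $\mu$ of rank $r$, let $\Theta_{i,\mu}$ be the character of $\GL(r,\F_q)$ obtained by parabolic induction from
\[
\bigotimes_{a\in\Xi_i}(\hat\xi_a\circ\det)\,\Theta_{\mu^a}.
\]
It is irreducible \cite{Gre}, and by definition $\Theta_{\cC_i}:=\Theta_{i,\lambda}$. Let $m_\mu$ be the multiplicity of the trivial character in $\bigotimes_i\Theta_{i,\mu}$.

Let $A_\beta(t)$ be the Kac polynomial of the star-shaped quiver. It counts the absolutely indecomposable representations of dimension $\beta$ over finite fields. It is zero unless $\beta$ is a root, and it equals $1$ for a real root \cite{Kac1}. Take variables $y=(y^a_j)$, and let $s_\mu(y)$ be the character of $V_\mu$. The following formula is essentially in \cite{Let2,Sco}; we include the short proof.

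\begin{lemma}\label{l:exp}
We have
\[
1+\sum_\mu m_\mu\, s_\mu(y)=\exp\Bigl(\sum_{l\ge1}\frac1l\sum_{\xi^\beta=1}A_\beta(q^l)\,y^{l\beta}\Bigr),
\]
where $\mu$ and $\beta$ run over the multipartitions and the weights of positive rank.
\end{lemma}

\begin{proof}
By transitivity of induction, the coefficient of $y^\beta$ on the left is the multiplicity of the trivial character in a tensor product of $k$ characters. The $i$-th of them is induced from the linear character $\prod_{a\in\Xi_i}\hat\xi_a\circ\det$ of a parabolic subgroup of type $(\beta^a_j)_{a\in\Xi_i,\,j}$. By Mackey's formula, this multiplicity counts the isomorphism classes of $k$-tuples of flags $P$ over $\F_q$, of weight $\beta$, for which the character
\[
g\longmapsto\prod_a\hat\xi_a\bigl(\det(g|_{W_a})\bigr)
\]
of $\Aut P$ is trivial. Here the $W_a$ are the coarse graded pieces of $P$.

Write $P=\bigoplus_tP_t^{\oplus n_t}$ with distinct indecomposables $P_t$. Over $\ov{\F}_q$, $P_t$ splits into $d_t$ conjugate indecomposables of some weight $\beta_t$. The group $\Aut P$ is an extension of $\prod_t\GL(n_t,\F_{q^{d_t}})$ by a unipotent group. On the $t$-th factor our character is the composite of the determinant, the norm to $\F_q^\times$, and the character attached to $\xi^{\beta_t}$. So it is trivial if and only if $\xi^{\beta_t}=1$ for all $t$.

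We are therefore counting the Frobenius-stable finite multisets of indecomposables over $\ov{\F}_q$ whose weights satisfy $\xi^{\beta}=1$. Their generating function is the right hand side.
\end{proof}

\subsection{Tensor products}

Since $A_\beta$ is invariant under the Weyl group of $L$, we can write
\[
\sum_\beta A_\beta(t)\,y^\beta=\sum_\mu v_\mu(t)\,s_\mu(y),
\]
with both sums taken over positive rank.

\begin{theorem}[Letellier]\label{t:let}
The polynomial $v_\mu(t)$ has non-negative integer coefficients. It is non-zero if and only if $\mu$ is a root, and it equals $1$ if $\mu$ is a real root.
\end{theorem}

\begin{proof}
Suppose first that each $\Xi_i$ has one element. Then the $v_\mu$ are the generic multiplicities of \cite{Let1,Let2}, by the formula of \cite{HLR} for Kac polynomials. Their positivity, and their non-vanishing for roots, are proved in \cite[\S3]{Let2}.

In general, the series is obtained from the one just considered, with $n$ replaced by a larger number, by taking the $i$-th set of variables to be the union of the sets $(y^a_j)_j$ for $a\in\Xi_i$. Positivity follows from the Littlewood--Richardson rule. The union of the partitions $\mu^a$ $(a\in\Xi_i)$ has Littlewood--Richardson coefficient $1$ in their product. So $v_\mu\neq0$ whenever $\mu$ is a root. Finally, positivity gives $v_\mu\le A_\mu$ coefficientwise, and the remaining statements follow.
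\end{proof}

\begin{theorem}\label{t:char}
Let $\cC_1,\dots,\cC_k$ be split classes in $\GL(n,\F_q)$. The following are equivalent:
\begin{enumerate}
\item[\rm(a)] $\Theta_{\cC_1}\otimes\cdots\otimes\Theta_{\cC_k}$ contains the trivial character;
\item[\rm(b)] $1\in\widetilde\cC_1\cdots\widetilde\cC_k$ in $\GL(n,\C)$.
\end{enumerate}
If the characteristic exceeds a bound depending only on $n$ and $k$, they are also equivalent to:
\begin{enumerate}
\item[\rm(c)] there are $A_i\in\GL(n,\ov{\F}_q)$, conjugate to elements of $\cC_i$, with $A_1\cdots A_k=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\mu\in\cR$, let $U_\mu$ be a graded vector space with Poincar\'e polynomial $v_\mu(t)$. The condition $\xi^\beta=1$ depends only on the sizes $|\beta^a|$. So Lemma~\ref{l:exp} says that $m_\lambda$ is the value at $t=q$ of the graded multiplicity of $V_\lambda$ in
\[
\Sym\Bigl(\bigoplus_{\mu\in\cR}V_\mu\otimes U_\mu\Bigr).
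\]
By Theorem~\ref{t:let} and Proposition~\ref{p:adm}, $m_\lambda\neq0$ if and only if $\lambda$ is admissible. The embedding $\F_q^\times\to\C^\times$ does not change $\cR$. Hence (a) and (b) are equivalent by Theorem~\ref{t:main}.

For fixed $n$ and $k$ there are finitely many Jordan types. Admissibility depends only on which of finitely many monomials $\xi^\mu$ equal $1$. So Theorem~\ref{t:main} for these $n$ and $k$ is a first order sentence in the language of fields. As it holds over $\C$, it holds over every algebraically closed field of sufficiently large characteristic. This gives the equivalence with (c).
\end{proof}

\end{document}
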